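\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
}

\def\ra{\rightarrow}
\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Sel{{\rm Sel}}

\title{Rational points on random \\ elliptic and Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\Q$. It is called
locally soluble if it has points over every completion of $\Q$,
and it satisfies the Hasse principle if local solubility implies
$X(\Q)\neq\emptyset$. Bogomolov and Tschinkel proved that rational
points on Enriques surfaces \cite{bt-enriques} and on elliptic K3
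surfaces \cite{bt-k3} become Zariski dense after a finite extension.
That extension is the field of definition of auxiliary curves and
points, and it changes with the surface (see \cite{lai-nakahara}
for bounds on its degree). Two questions arise. Are there points,
and are they dense, over the ground field? Can one extension serve
for a whole family?

The Hasse principle is known for almost all members of several
families of rationally connected varieties
\cite{bls,browning-zanoli,frei-sofos}. For surfaces of Kodaira
dimension $0$ or $1$ the main tool is Swinnerton-Dyer's descent in
a pencil \cite{cssd,sk-sd,harpaz-sk,ct-sk}. It has been applied when
the Jacobians of the fibers have a rational isogeny or are twists
of one another. For K3 surfaces this forces a large Picard number.

\

Here we treat surfaces with no structure of this kind. They are
the double covers
$$
X_{a,F}:\qquad a\,w^2=F(x,y;s,t)
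$$
of $\P^1\times\P^1$, where $F$ is an arbitrary form of bidegree
$(4,n)$ and $n\ge 4$ is even. For $n=4$ they are K3 surfaces with
$18$ moduli, of generic Picard number $2$. For $n\ge 6$ they are
elliptic surfaces of Kodaira dimension $1$. Let $a\neq0$ and the
coefficients of $F$ range over the integers in $[-H,H]$, and let
$H\ra\infty$. We prove that {\em for every $n$ the Hasse principle
holds for $100\%$ of these surfaces}, and that a positive proportion
of them are locally soluble (Theorem \ref{thm:hasse}). Moreover,
{\em on $100\%$ of the locally soluble K3 surfaces the $\Q$-points
are Zariski dense} (Theorem \ref{thm:k3}). We also answer the second
question for Horikawa's family of Enriques surfaces: {\em for every
$\eps>0$ there is one number field over which all but a proportion
$\eps$ of its members over $\Q$ have dense rational points}
(Theorem \ref{thm:enriques}).

As in \cite{sk-sd,harpaz-sk}, we look for a fiber whose class
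generates the $2$-Selmer group of its Jacobian. We choose the fiber
so that most prime factors of $a$ have no effect on this group.
A bounded number of the remaining prime factors remove all other
classes, by the method of Mazur and Rubin \cite{mazur-rubin}.
A given fiber succeeds only with a small probability, and the main
point is that different fibers succeed almost independently. This
comes from the averages of Bhargava, Shankar and Swaminathan
\cite{bs,bss} and from the large sieve.

The step from the Selmer group to a rational point uses the converse
theorem of the recent preprint \cite{converse}. It enters only in the
last lines of the proof of \ref{prop:twist}, where it could be replaced
by the finiteness of Tate--Shafarevich groups. We do not obtain the
Hasse principle for a fixed value of $a$, nor Zariski density for
$n\ge 6$, nor density over $\Q$ itself for almost all Enriques surfaces.

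\section{Curves of genus one - Generalities}

Let $V\simeq\Z^5$ be the lattice of integral binary quartic forms.
For $f\in V$ we write $\|f\|$ for the largest absolute value of a
coefficient, $I,J$ for the usual invariants and
$\Delta=(4I^3-J^2)/27$ for the discriminant. If $\Delta(f)\neq 0$ then
$C_f: w^2=f(x,y)$ is a curve of genus one, with Jacobian
$E_f: y^2=x^3-\frac{I}{3}x-\frac{J}{27}$.
The four roots of $f$ form a torsor under $E_f[2]$, and we denote its
class by $[f]\in H^1(\Q,E_f[2])$. Over any extension of $\Q$ this class
vanishes if and only if $f$ has a root, and it is in the image of the
Kummer map if and only if $C_f$ has a point. The curve $E_{df}$ is the
quadratic twist of $E_f$ by $d$, and $[df]=[f]$ under the identification
$E_{df}[2]=E_f[2]$. We write $\Sel(E)$ for the $2$-Selmer group of $E$
and put $\Sel(f)=\Sel(E_f)$.

Let $p\ge 5$ be a prime. If $p^2\nmid\Delta(f)$ then $C_f$ has at most
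one node modulo $p$. In this case $C_f(\Q_p)\ne\emptyset$, and $E_f$ has
good reduction or reduction of type $I_1$. If $p\nmid\Delta(f)$, the
{\em type} of $f$ at $p$ is the list of degrees of its irreducible
factors modulo $p$. If $p\mid\Delta(f)$ then $f$ has no type.

\begin{defn}
A prime $p\ge5$ is {\em silent} for $f$ if $f$ has type $(1,3)$ at $p$.
\end{defn}

At a silent prime $f$ has a root in $\Q_p$ and $E_f(\Q_p)[2]=0$.
The types $(1,1,2)$ and $(4)$ are those for which Frobenius has order $2$
on $E_f[2]$, and then $E_f(\Q_p)/2\simeq\F_2$. Among all forms modulo $p$,
each of these two types has density $\frac14(1-p^{-1})(1-p^{-2})$.
The type $(1,3)$ has density
$$
\sigma_p=\tfrac13(1-p^{-2})^2\ \ge\ \tfrac14 .
$$

We will use three results from the literature. The height of a form
is $\max(|I|^3,J^2/4)$. Elliptic curves over $\Q$ are taken up to
isomorphism, with their usual naive height.

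\begin{thm}{\rm \cite[Theorems 2.1, 2.11, 2.13, 3.5 and \S3]{bs}}
\label{thm:bs}
\begin{enumerate}
\item The number of ${\rm GL}_2(\Z)$-classes of irreducible forms in $V$
of height $\le X$ is asymptotic to a positive multiple of $X^{5/6}$.
The proportion of these classes satisfying a given invariant congruence
condition tends to the density of that condition.
\item The proportion of these classes with $p^2\mid\Delta$ for some
prime $p>Y$ has upper limit $O(1/\log Y)$.
\item Two locally soluble forms $f,f'$ with the same invariants and the
same Selmer class satisfy $f'=\det(\gamma)^{-2}f\circ\gamma$ for some
$\gamma\in{\rm GL}_2(\Q)$. If $y^2=x^3+Ax+B$ is the minimal short
Weierstrass equation of $E$, then every element of $\Sel(E)$ is the
class of a form in $V$ with invariants $(-2^4\cdot3A,\,-2^6\cdot27B)$.
\end{enumerate}
\end{thm}

\begin{thm}{\rm \cite[Theorem 1.1]{bss}}\label{thm:bss}
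The sum of $|\Sel(E)|^2$ over the elliptic curves $E/\Q$ of height
$\le X$ is $O(X^{5/6})$.
\end{thm}

\begin{thm}{\rm \cite{converse}}\label{thm:converse}
If the $2^\infty$-Selmer group of an elliptic curve $E/\Q$ has corank
one, then $E(\Q)$ has rank one.
\end{thm}

Throughout, $S$ is a finite set of places containing $\infty,2,3$, and
$m_S$ is $8$ times the product of the primes in $S$. A prime
$q\equiv1\bmod m_S$ is a square in $\Q_v$ for all $v\in S$.

\subsection{Twists}

Fix $R\ge1$. Let $f\in V$ be irreducible, with $C_f$ locally soluble,
$E_f(\Q)[2]=0$ and $\dim\Sel(f)=k+1\le R+1$. Choose linear forms
$\lambda_1,\dots,\lambda_k$ on $\Sel(f)$ whose common kernel is
$\{0,[f]\}$.

\begin{defn}\label{defn:Q}
For $i\le k$ let ${\cal Q}_i(f)$ be the set of primes $q\ge5$ at which
$f$ has type $(1,1,2)$ and the localization
$\Sel(f)\ra E_f(\Q_q)/2=\F_2$ equals $\lambda_i$. For $k<i\le R$ let
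${\cal Q}_i(f)$ be the set of silent primes. Put
$$
{\cal Q}(f)=\prod_{i=1}^R{\cal Q}_i(f),\qquad
\alpha(f)=2^{-k(k+2)}3^{k-R}\ \ge\ \alpha_0:=2^{-R(R+2)}.
$$
\end{defn}

\begin{prop}\label{prop:twist}
Let $(q_1,\dots,q_R)\in{\cal Q}(f)$ consist of distinct primes outside $S$,
and let $d=d_0q_1\cdots q_R$ with $d_0$ a non-zero integer. Assume that
\begin{enumerate}
\item[\rm(a)] $d$ is a square in $\Q_v$ for all $v\in S$;
\item[\rm(b)] $E_f(\Q_p)[2]=0$ for all $p\notin S$ with $p\mid d_0$ or
$p^2\mid\Delta(f)$.
\end{enumerate}
Then $C_{df}(\Q)$ is infinite.
\end{prop}

{\em Proof.}
Put $\Sigma=\{q_1,\dots,q_k\}$. By (b), no prime of $\Sigma$ divides $d_0$.
At a place outside $\Sigma$ one of the following holds: $d$ is a square;
the place is an odd prime and there is no local $2$-torsion; the twist is
unramified and the reduction is good or of type $I_1$. In each case the
local conditions defining $\Sel(f)$ and $\Sel(df)$ coincide
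\cite[Lemma 2.10]{mazur-rubin}. At the primes of $\Sigma$ they intersect
in $0$ \cite[Lemma 2.11]{mazur-rubin}.

Let $\Sel_\Sigma\subset\Sel(f)\subset\Sel^\Sigma$ be the groups obtained
by imposing the zero condition, respectively no condition, at $\Sigma$.
By construction $\Sel_\Sigma=\{0,[f]\}$. Poitou--Tate duality gives
$\dim\Sel^\Sigma/\Sel_\Sigma=k$ \cite[Lemma 3.2]{mazur-rubin}, so
$\Sel^\Sigma=\Sel(f)$. Hence $\Sel(df)\subset\Sel(f)$, and therefore
$\Sel(df)=\Sel_\Sigma\simeq\Z/2$.

Since there is no rational $2$-torsion, the $2^\infty$-Selmer group of
$E_{df}$ is either $\Q_2/\Z_2$ or a non-trivial finite cyclic group.
In the second case it would be the $2$-primary part of the
Tate--Shafarevich group, which carries a non-degenerate alternating
pairing when finite \cite{cassels}. This is impossible. By
\ref{thm:converse}, $E_{df}(\Q)$ has rank one. The image of the Kummer map
is then all of $\Sel(df)$, and $C_{df}\simeq E_{df}$.

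\subsection{Averages}

Fix $\delta>0$ and an integer $M\ge1$. Let ${\cal T}(L)$ be the set of
$f\in V$ with $\|f\|\le L$ and $|\Delta(f)|\ge\delta L^6$.
Let ${\cal S}(L)\subset{\cal T}(L)$ consist of the irreducible forms such
that $C_f$ is locally soluble, $E_f(\Q)[2]=0$, and every integer $m$ with
$m^2\mid\Delta(f)$ divides $M$. Let ${\cal G}(L)\subset{\cal S}(L)$ be
the subset where $\dim\Sel(f)\le R+1$.

\begin{lm}\label{lm:count}
As $L\ra\infty$ the following hold, with constants depending only on
$\delta$ and $M$.
\begin{enumerate}
\item At most $(O(1/\log Y)+o(1))L^5$ forms in ${\cal T}(L)$ are reducible
or satisfy $p^2\mid\Delta$ for some $p>Y$.
\item A given curve $E$ is isomorphic to $E_f$ for $O(|\Sel(E)|)$ forms
$f\in{\cal S}(L)$.
\item $|{\cal S}(L)\setminus{\cal G}(L)|\ll2^{-R}L^5$.
\end{enumerate}
\end{lm}

{\em Proof.}
Suppose that $f,f'\in{\cal T}(L)$ and $f'=m^{-2}f\circ\gamma$, where
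$\gamma$ is a primitive integral matrix of determinant $\pm m$.
The forms $f/L$ and $f'/L$ lie in a fixed compact set of separable forms,
and $\gamma$ takes the roots of one to the roots of the other. Hence
$\gamma/\sqrt m$ is bounded. For $m=1$ this shows that a
${\rm GL}_2(\Z)$-class meets ${\cal T}(L)$ in $O(1)$ forms. There are
$o(L^5)$ reducible forms, so (1) follows from \ref{thm:bs}.

In general we may change bases so that $\gamma={\rm diag}(1,m)$. The first
two coefficients of $f$ are then divisible by $m^2$ and $m$ respectively,
which gives $m^2\mid\Delta(f)$. For $f\in{\cal S}(L)$ this leaves $O(1)$
matrices $\gamma$. Thus $O(1)$ forms in ${\cal S}(L)$ have given invariants
and a given Selmer class. If $f,f'\in{\cal S}(L)$ have isomorphic Jacobians,
then $(I',J',\Delta')=(r^4I,r^6J,r^{12}\Delta)$ with $r\in\Q^*$, and the
numerator and denominator of $r$ divide $M$. This proves (2). Finally,
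(3) follows from (2) and \ref{thm:bss}.

\begin{defn}
A {\em system of size $Z$} is a collection $P_1,\dots,P_R$ of disjoint
finite sets of primes $q\equiv1\bmod m_S$, such that each set has at least
$Z$ elements and all of them exceed $Z$. We denote by $\mu$ the uniform
probability measure on $P_1\times\dots\times P_R$.
\end{defn}

\begin{prop}\label{prop:vectors}
Fix a system of size $Z>\max(3,M)$. To each $f\in{\cal G}(L)$ one can
attach a number $\kappa(f)\ge0$ and a vector $\Phi(f)$ in a Euclidean
space, such that $\|\Phi(f)\|\ll1$,
$\langle\Phi(f),\Phi(f')\rangle\ge0$, and
\begin{align*}
|\mu({\cal Q}(f))-\alpha(f)|^2&\ll Z^{-1}+\kappa(f),\\
|\mu({\cal Q}(f)\cap{\cal Q}(f'))-\alpha(f)\alpha(f')|^2
&\ll Z^{-1}+\kappa(f)+\kappa(f')+\langle\Phi(f),\Phi(f')\rangle .
\end{align*}
Moreover, for $L$ large in terms of the system,
$$
\sum_{f\in{\cal G}(L)}\kappa(f)\ll\frac{L^5}{Z},\qquad
\sum_{f,f'\in{\cal G}(L)}\langle\Phi(f),\Phi(f')\rangle\ll\frac{L^{10}}{Z}.
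$$
The constants depend only on $\delta,M,R$.
\end{prop}

{\em Proof.}
Consider the following combinations of the characteristic functions of the
types at $q$:
$$
\chi_q={\bf 1}_{(1,1,2)}-{\bf 1}_{(4)},\qquad
\tau_q={\bf 1}_{(1,1,2)}+{\bf 1}_{(4)},\qquad
\psi_q={\bf 1}_{(1,3)} .
$$
Their means on $V/qV$ are $0$, $\frac12+O(q^{-1})$ and
$\frac13+O(q^{-1})$. Subtracting the means and letting $q$ run over $P_i$,
we obtain from every $g\in V$ three vectors in $\R^{P_i}$. We use the inner
product given by the uniform probability measure on $P_i$, so these vectors
have norm $\le1$.

For every non-zero $\xi\in\Sel(f)$ choose a representative $g_\xi\in V$ as
in \ref{thm:bs}(3). It has height $O(L^6)$, and it is irreducible because
$\xi\ne0$ and $E_f(\Q)[2]=0$. Let ${\cal V}_i(f)$ be the family of all
vectors in $\R^{P_i}$ obtained from the forms $g_\xi$. Put
$$
\kappa(f)=\sum_i\sum_{v\in{\cal V}_i(f)}\langle v,1\rangle^2,\qquad
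\Phi(f)=\bigoplus_i\sum_{v\in{\cal V}_i(f)}v\otimes v .
$$
Then $\langle\Phi(f),\Phi(f')\rangle$ is the sum of the numbers
$\langle v,v'\rangle^2$ over all $i$, $v\in{\cal V}_i(f)$ and
$v'\in{\cal V}_i(f')$.

Let $q\in P_i$. Since $q^2\nmid\Delta(f)$, the discriminants of $f$ and
$g_\xi$ have the same valuation at $q$. Hence $\tau_q(g_\xi)=\tau_q(f)$ and
$\psi_q(g_\xi)=\psi_q(f)$. If $\tau_q(f)=1$, then $\chi_q(g_\xi)$ is $1$
or $-1$ according as $\xi$ vanishes at $q$ or not. Therefore the
characteristic function of ${\cal Q}_i(f)$ on $P_i$ is $\psi_q(g_{[f]})$
for $i>k$, and
$$
2^{-k-1}\Bigl(\tau_q(g_{[f]})+\sum_{\xi\ne0}(-1)^{\lambda_i(\xi)}
\chi_q(g_\xi)\Bigr)
$$
for $i\le k$. Up to $O(Z^{-1})$ it is the constant $\frac13$, respectively
$2^{-k-2}$, plus a linear combination of ${\cal V}_i(f)$ with bounded
coefficients. Taking inner products and multiplying over $i$ gives the
first two inequalities.

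By \ref{thm:bs}(1), as $g$ runs over the classes of irreducible forms of
height $O(L^6)$, the coordinates of each of the three vectors $v(g)$ become
independent, with mean zero. So the averages of $\langle v(g),1\rangle^2$
over $g$ and of $\langle v(g),v'(g')\rangle^2$ over $(g,g')$ are at most
$|P_i|^{-1}+o(1)$. By \ref{lm:count}(2), each class occurs as $g_\xi$ for
$O(1)$ pairs $(f,\xi)$ with $f\in{\cal G}(L)$. This gives the last two
inequalities.

\subsection{Multisections}

For $u=(s,t)$ we write $F_u$ for the quartic form $F(x,y;s,t)$. The fiber of
$X_{a,F}$ over $(s:t)$ is isomorphic to $C_{aF_u}$. When $n=4$, the
projection to $(x:y)$ is a second fibration into curves of genus one, and
this fiber is a multisection of it. The next statement is the criterion
of saliently ramified multisections \cite{bt-enriques}, in a form which needs
no extension of the field.

\begin{prop}\label{prop:salient}
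Let $n=4$ and let $K$ be a number field. Suppose that the fiber $C$ over
$u\in\P^1(K)$ is smooth and that $C(K)$ is infinite. Suppose also that $F_u$
has a root $(x_0:y_0)$ for which $F(x_0,y_0;s,t)$ has four distinct roots.
Then $X_{a,F}(K)$ is Zariski dense.
\end{prop}

{\em Proof.}
For $P\in C$ let $P'$ be the point obtained by changing the sign of $w$.
The points $P,P'$ lie in one fiber of the second fibration. The class of
$P-P'$ is a section of the Jacobian of that fibration, pulled back to the
open subset of $C$ over which it is smooth. This section is not zero, but
it vanishes above $(x_0:y_0)$. Torsion subschemes are \'etale, so it has
infinite order. By Merel's theorem \cite{merel} it takes a torsion value at
only finitely many $P\in C(K)$. Thus infinitely many fibers of the second
fibration have infinitely many $K$-points.

\section{Fibers of a random surface}

Let ${\cal F}(H)$ be the set of forms of bidegree $(4,n)$ with integer
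coefficients in $[-H,H]$. Put $T=\lfloor\sqrt H\rfloor$ and $L_0=HT^n$.

\begin{defn}
A {\em window} consists of a closed square of positive area in
$[-1,1]^2\setminus\{0\}$ and a residue class in $(\Z/M_0)^2$, where all prime
factors of $M_0$ lie in $S$. It determines the set $U$ of those $u\in\Z^2$
in the residue class for which $u/T$ lies in the square.
\end{defn}

We fix a window and take $H$ large, so that $|U|\asymp T^2$. The symbols
$\Pr$ and $\E$ refer to independent uniform choices of
$$
F\in{\cal F}(H),\qquad u,u'\in U,\qquad a\in\Z,\ \ 0<|a|\le A .
$$
All estimates are uniform in $1\le A\le H$. Constants may depend on $n$ and
on the window. We have $\Pr(d\mid a)\le1/d$ for all $d$. The distribution of
$F$ modulo any $m\le H$, and that of $u$ modulo any $m\le T$, is bounded by a
constant multiple of the uniform one. We write $D=\det(u,u')$. If $D$ is
prime to $m$ and $F$ is uniform modulo $m$, then $F_u$ and $F_{u'}$ are
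independent and uniform modulo $m$.

\subsection{Pairs of fibers}

\begin{lm}\label{lm:fibers}
Fix primitive vectors $u,u'\in U$ with $D\neq0$. For all $f,f'\in V$,
$$
\Pr(F_u=f)\ll L_0^{-5},\qquad
\Pr(F_u=f,\ F_{u'}=f')\ll T^{10}L_0^{-10}.
$$
There is a unit $\lambda$ modulo $D$ such that
$F_{u'}\equiv\lambda F_u\bmod D$ for all $F$.
\end{lm}

{\em Proof.}
The five coefficients of $F_u$ are the values at $u$ of five independent
binary forms of degree $n$. By Gauss's lemma, an integral form vanishing
at $u$ is an integral multiple of a linear form of norm $\asymp T$. Norms of
forms are multiplicative up to constants. So $O((H/T)^n)$ forms of norm
$\le2H$ vanish at $u$, and $O((H/T^2)^{n-1})$ vanish at both $u$ and $u'$.
Dividing by $H^{n+1}$ gives the two bounds. Finally, $u'$ is congruent
modulo $D$ to a unit multiple of $u$.

\

The pair $(F_u,F_{u'})$ is thus confined to a sublattice of large index.
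Averaging over $u$ and $u'$ removes the effect of this.

\begin{prop}\label{prop:mixing}
Let $\Phi$ be a map from $V$ to the unit ball of a Euclidean space,
vanishing for $\|f\|>(n+1)L_0$. Suppose that
$\langle\Phi(f),\Phi(f')\rangle\ge0$ for all $f,f'$, and that the sum of all
these inner products is at most $\beta L_0^{10}$, where $0<\beta\le1$. Then
$$
\E\bigl({\bf 1}_{u,u'\ {\rm primitive}}\,
\langle\Phi(F_u),\Phi(F_{u'})\rangle\bigr)\ll\beta^{1/42}+T^{-2}.
$$
\end{prop}

{\em Proof.}
For $h\in(\Q/\Z)^5$ put
$\widehat\Phi(h)=L_0^{-5}\sum_f\Phi(f)e^{2\pi i\,h\cdot f}$.
By positivity $\|\widehat\Phi(h)\|^2\le\beta$. The points $h$ of order at most
$2T^2$ are at mutual distance at least $(2T^2)^{-2}\gg L_0^{-1}$. The large
sieve in several variables \cite{huxley}, applied to each coordinate of
$\Phi$, shows that the sum of $\|\widehat\Phi(h)\|^2$ over these points
is $O(1)$.

Put $z=\beta^{-1/42}$. For a fixed primitive $u$, each value of $D$ is taken
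by $O(1)$ vectors $u'\in U$, and $|D|\le2T^2$. Hence
$$
\Pr(|D|<T^2/z)\ll z^{-1}+T^{-2},\qquad \Pr(d\mid D,\ D\ne0)\ll d^{-1}.
$$
If $u,u'$ are primitive and $|D|\ge T^2/z$, then by \ref{lm:fibers} the
average of $\langle\Phi(F_u),\Phi(F_{u'})\rangle$ over $F$ is
\begin{align*}
\ll\frac{T^{10}}{L_0^{10}}\sum_{f'\equiv\lambda f\ (D)}
\langle\Phi(f),\Phi(f')\rangle
&=\frac{T^{10}}{|D|^5}\sum_{Dh=0}
\langle\widehat\Phi(\lambda h),\widehat\Phi(h)\rangle\\
&\le z^5\sum_{Dh=0}\|\widehat\Phi(h)\|^2 .
\end{align*}
Now average over $u,u'$. There are at most $z^{36}$ points $h$ of order
$\le z^6$, and they contribute at most $z^{41}\beta=z^{-1}$. Any other point
occurs with probability $O(z^{-6})$, so the other points together contribute
$O(z^{-1})$.

\subsection{Silent primes}

Fix $0<\theta<\frac12$. Let $a^\flat$ and $a^\sharp$ be the products of the
primes $p\notin S$ dividing $a$ with $p\le H^\theta$ and $p>H^\theta$
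respectively. For squarefree $m$ prime to $S$, put
$W_m(f)=\prod_{p\mid m}\sigma_p^{-1}$ if all primes dividing $m$ are silent
for $f$, and $W_m(f)=0$ otherwise. For $p\notin S$ let $\rho_p(F)$ be the mean
of $W_p(F_u)$ over all $u$ modulo $p$. Let $\nu_p(F)$ be the proportion of $u$
modulo $p^2$ for which $p^2\mid\Delta(F_u)$.

\begin{defn}
The pair $(a,F)$ is {\em regular} if
$$
a^\flat\le H^{1/5},\qquad
\sum_{p\mid a,\ p\notin S}|\rho_p(F)-1|\le\tfrac12,\qquad
\sum_{p\le T,\ p\notin S}\nu_p(F)\le\tfrac12 .
$$
\end{defn}

\begin{lm}\label{lm:regular}
For $p\le H$ outside $S$ we have $\E(\rho_p-1)^2\ll p^{-1}$.
The probability that $(a,F)$ is not regular is
$\ll\theta+\sum_{p\notin S}p^{-3/2}$. The constants depend only on $n$.
\end{lm}

{\em Proof.}
For the first bound we may take $F$ uniform modulo $p$. The variables
$W_p(F_u)-1$ are bounded. Two of them are independent with mean zero unless
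$p\mid D$, and this happens for a proportion $O(p^{-1})$ of the pairs.
In the same way $\E\,\nu_p\ll p^{-2}$ for $p\le T$, because the condition
$p^2\mid\Delta$ has density $O(p^{-2})$ in $V$. So both sums in the definition
have expectation $\ll\sum_{p\notin S}p^{-3/2}$. Also
$\E\log a^\flat\le\sum_{p\le H^\theta}p^{-1}\log p\ll\theta\log H$.
Now apply Markov's inequality.

\

Fix a prime $\ell\notin S$ and a number $Y$. Let $U(a,F)$ be the set of
$u\in U$ such that
\begin{itemize}
\item every prime $p\notin S$ dividing $a\ell$ is silent for $F_u$;
\item $p^2\nmid\Delta(F_u)$ for all primes $p\le Y$ outside $S$.
\end{itemize}
We write $\Pr^*$ for probabilities in which $(a,F)$ is chosen as before, and
vectors $u,u',\dots$ are then drawn independently and uniformly from $U(a,F)$.
The proportion of $U$ occupied by $U(a,F)$ may be very small. Nevertheless,
events which are rare for $\Pr$ remain rare for $\Pr^*$.

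\begin{prop}\label{prop:transfer}
From the regular pairs with $\rho_\ell(F)\ge\frac12$ one can remove a set of
probability $o(1)$, as $H\ra\infty$, so that the remaining set ${\cal R}$ has
the following properties. The set $U(a,F)$ is non-empty for
$(a,F)\in{\cal R}$, and for every set ${\cal B}$ of triples $(F,u,u')$
$$
{\Pr}^*\bigl((a,F)\in{\cal R},\ (F,u,u')\in{\cal B}\bigr)\ll
\Pr({\cal B})^{1/2}.
$$
The constant may depend on $\theta$, but not on $Y$.
\end{prop}

{\em Proof.}
We may assume $\ell,Y<H^\theta$. Let $m$ be the least common multiple of
$\ell$ and $a^\flat$, and let $m'$ be the product of the squares of the primes
$p\le Y$ outside $S$. Define $U^\flat\subset U$ like $U(a,F)$, omitting the
conditions at the primes dividing $a^\sharp$. For given $a$ it depends only on
$F$ modulo $mm'$. For the pairs under consideration $mm'=o(T)$, and the Chinese
remainder theorem gives
\begin{equation}\label{eq:flat}
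\frac{|U^\flat|}{|U|}=(1+o(1))\prod_{p\mid m}\sigma_p\rho_p
\prod_{p\mid m',\ p\nmid m}(1-\nu_p)\ \ge\ \frac19\prod_{p\mid m}\sigma_p
=H^{-o(1)}.
\end{equation}

Fix $a$ and a class of $F$ modulo $mm'$ for which this lower bound holds.
Let $\overline W$ be the mean of $W_{a^\sharp}(F_u)$ over $U^\flat$, and
suppose first that $F$ is uniform modulo $a^\sharp$. The number $a^\sharp$
has at most $1/\theta$ prime factors, so $W_{a^\sharp}\le4^{1/\theta}$.
A proportion $O(H^{-\theta})$ of the pairs $u,u'\in U$ have
$\gcd(D,a^\sharp)>1$. The other pairs contribute nothing to the mean of
$(\overline W-1)^2$. By (\ref{eq:flat}) this mean is at most
$H^{-\theta+o(1)}$. Since $mm'a^\sharp\le\ell m'H$, the true distribution of
$F$ modulo $mm'a^\sharp$ is at most the uniform one times a constant depending
on $\ell$ and $Y$. Hence $\overline W\ge\frac9{10}$ outside a set of
probability $o(1)$. This defines ${\cal R}$, and on ${\cal R}$
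$$
|U(a,F)|\ge\frac{|U|}{10}\prod_{p\mid ma^\sharp}\sigma_p .
$$

The uniform measure on $U(a,F)$ therefore has density at most
$10\cdot4^{1+1/\theta}W_{a^\flat}(F_u)$ with respect to the uniform measure on
$U$. The probability to be estimated is $\ll\E({\bf 1}_{\cal B}\Psi)$, where
$\Psi(F,u,u')$ is the average over $a$ of
$$
{\bf 1}_{a^\flat\le H^{1/5}}\,W_{a^\flat}(F_u)\,W_{a^\flat}(F_{u'}).
$$
By Cauchy--Schwarz it suffices to show that $\E\,\Psi^2\ll1$. Write $\Psi^2$
as an average over pairs $a_1,a_2$. Each term depends on $F,u,u'$ modulo an
integer $\le H^{2/5}$, so up to a constant we may take them uniform modulo
that integer. The mean of the term then factors over primes. The factor at
$p$ is at most
$$
1+\frac{32}{p}({\bf 1}_{p\mid a_1}+{\bf 1}_{p\mid a_2})
+256\cdot{\bf 1}_{p\mid a_1}{\bf 1}_{p\mid a_2},
$$
because $W_p\le4$ and $p\mid D$ with probability at most $2/p$. Expanding the
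product and using $\Pr(d\mid a_i)\le1/d$, we find
$\E\,\Psi^2\ll\prod_p(1+320p^{-2})\ll1$.

\subsection{Splitting off prime factors}

The following use of Tur\'an's inequality goes back to K\'atai \cite{katai}.

\begin{lm}\label{lm:katai}
Given $S,R,Z$ and $\eps>0$, there are finitely many systems of size $Z$ with
the following property for all large $A$. Let $\phi:\Z\ra[0,1]$ be a function.
Suppose that for each of these systems and each $1\le A'\le A$, the mean of
$\phi(aq_1\cdots q_R)$ over $0<|a|\le A'$ and $q_i\in P_i$ is at most $\eps$.
Then the mean of $\phi(a)$ over $0<|a|\le A$ is at most $10\eps$.
\end{lm}

{\em Proof.}
Put $\zeta=1+1/R$. Call a block the set of primes $q\equiv1\bmod m_S$ in an
interval $(\zeta^j,\zeta^{j+1}]$. By the prime number theorem in progressions,
for large $j$ a block has at least $Z$ elements, all exceeding $Z$. Choose
disjoint finite unions $\Pi_1,\dots,\Pi_R$ of such blocks, with all sums
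$\Lambda_i=\sum_{q\in\Pi_i}q^{-1}$ large. Our systems consist of one block
from each $\Pi_i$.

Let $\omega_i(a)$ be the number of prime factors of $a$ in $\Pi_i$. In the
limit $A\ra\infty$ it has mean $\Lambda_i$ and variance at most $\Lambda_i$.
So, outside a proportion $\eps$ of the integers $a$, we have
$\omega_i(a)\ge\Lambda_i/\zeta$ for all $i$, and hence
$1\le e\prod_i\omega_i(a)/\Lambda_i$. Therefore
$$
\sum_{0<|a|\le A}\phi(a)\le2A\eps+\frac{e}{\prod\Lambda_i}
\sum_{q_i\in\Pi_i}\ \sum_{0<|a|\le A/q_1\cdots q_R}\phi(aq_1\cdots q_R).
$$
Consider one system, and let $Q$ be the product of the left ends of its
intervals. By the hypothesis with $A'=A/Q$, it contributes to the double sum
at most
$$
\eps\,\frac{2A}{Q}\prod_i|P_i|\le2A\,e\,\eps\prod_i\sum_{q\in P_i}q^{-1}.
$$
Summing over the systems gives the bound $2A(1+e^2)\eps$.

\section{Elliptic and K3 surfaces}

If the curve $F=0$ is smooth, which is the case for $100\%$ of the forms $F$,
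then $X_{a,F}$ is a smooth surface. Its canonical class is $n/2-2$ times the
fiber over $(s:t)$. Fix $N\ge1$. We call $X_{a,F}$ {\em rich} if at least $N$
smooth fibers over points $(s:t)\in\P^1(\Q)$ have infinitely many rational
points. We call it {\em $S$-soluble} if it has a $\Q_v$-point for every
$v\in S$.

By Dirichlet's theorem, every class in $\prod_{v\in S}\Q_v^*/\Q_v^{*2}$
contains integers
\begin{equation}\label{eq:b}
b=\pm\,\ell\prod_{p\in S}p^{e_p},\qquad e_p\in\{0,1\},
\end{equation}
with $\ell\notin S$ an arbitrarily large prime.

\begin{prop}\label{prop:main}
Let $\eps>0$, and let $S$ contain all primes up to a sufficiently large bound
depending on $\eps$ and $n$. Then there are $R$ and $Z$ with the following
property. For every system of size $Z$, all large $H$ and all $1\le A\le H$,
the probability that $X_{aq_1\cdots q_R,F}$ is $S$-soluble but not rich is at
most $\eps$. Here $(q_1,\dots,q_R)$ is chosen according to $\mu$,
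independently of $(a,F)$.
\end{prop}

{\em Proof.}
The surface is $S$-soluble if and only if $X_{a,F}$ is. By \ref{lm:regular},
for $\theta$ small and $S$ large the pair $(a,F)$ is regular outside a set of
probability $\eps/5$. Choose one representative (\ref{eq:b}) in each square
class. Take the primes $\ell$ so large that, outside a set of probability
$\eps/5$, we have $\rho_\ell(F)\ge\frac12$ for all of them.

\

{\em Step 1: windows.}
The points $(F/H,(F)_{p\in S})$ become equidistributed in the compact space
$[-1,1]^{5(n+1)}\times\prod_{p\in S}\Z_p^{5(n+1)}$. The locus where some
component defines a singular curve is closed and has measure zero. Remove an
open neighborhood of it whose closure has measure less than $\eps/5$.
For each $b$, the remaining points $(F_v)$ with $X_{b,F_v}(\Q_v)\ne\emptyset$
for all $v\in S$ form a compact set.

At such a point the implicit function theorem provides vectors $u_v$ such that
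the quartic $b(F_v)_{u_v}$ is separable and represents a non-zero square in
$\Q_v$. We may take $u_p\in\Z_p^2$ primitive and
$u_\infty\in(-1,1)^2\setminus\{0\}$. All these conditions are open. By
compactness we obtain finitely many pairs (representative $b$, window) with
the following property. Outside a set of probability $\eps/5$, if $X_{a,F}$ is
$S$-soluble, then for one of these pairs $a$ lies in the class of $b$ and
\begin{itemize}
\item[$(*)$] for all $u\in U$: no prime of $S$ divides $u$; the curve
$C_{bF_u}$ has points over $\Q_v$ for all $v\in S$;
$|\Delta(F_u)|\gg L_0^6$; and $v_p(\Delta(F_u))\ll1$ for $p\in S$.
\end{itemize}
Let $j_0$ be the number of these pairs, and put $\eps'=\eps/(30j_0)$.
Fix one pair. Let ${\cal A}$ be the event that $a$ lies in the class of $b$,
that $(*)$ holds, and that $(a,F)$ belongs to the set ${\cal R}$ of
\ref{prop:transfer}. It suffices to choose $Y,R,Z$ so that the probability
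that ${\cal A}$ holds and the surface is not rich is at most $5\eps'$.
Each parameter only has to be large in terms of the earlier ones, so one
choice will serve for all $j_0$ pairs.

\

{\em Step 2: one fiber.}
Put $L=(n+1)|b|L_0$. By $(*)$ there are $\delta$ and $M$, independent of $Y$
and $R$, such that the following holds on ${\cal A}$. If $u\in U(a,F)$, if
$F_u$ is irreducible, and if $p^2\nmid\Delta(F_u)$ for all $p>Y$, then
$bF_u\in{\cal S}(L)$. Indeed, $\Delta(F_u)$ is then squarefree outside $S$.
The silent prime $\ell$ gives a $\Q_\ell$-point on $C_{bF_u}$ and excludes
rational $2$-torsion.

Call $u$ {\em good} if it is primitive and $bF_u\in{\cal G}(L)$. On
${\cal A}$, a vector $u\in U(a,F)$ is not divisible by any prime $\le Y$.
So if it is not good, then either it is divisible by a prime $>Y$, or it is
primitive and $F_u$ or $bF_u$ lies in one of the exceptional sets of
\ref{lm:count}(1),(3). By \ref{lm:fibers}, under $\Pr$ these events have
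probability $\ll1/\log Y+2^{-R}+o(1)$. By \ref{prop:transfer} we can fix $Y$
and $R$ so that, for large $H$,
\begin{equation}\label{eq:good}
{\Pr}^*({\cal A},\ u\ \mbox{is not good})\le\eps'.
\end{equation}

\

{\em Step 3: many fibers.}
Choose an integer $m\ge\max(4N/\alpha_0,\ 8/(\eps'\alpha_0^2))$ and put
$\eta=\eps'\alpha_0^2/12$. Draw $u_1,\dots,u_m$ from $U(a,F)$ and put
$f_j=bF_{u_j}$. We claim that if $Z$ is large then, on ${\cal A}$ and outside a
set of probability $\eps'$, the $u_j$ define distinct points of $\P^1$ and
\begin{equation}\label{eq:indep}
\begin{split}
|\mu({\cal Q}(f_j))-\alpha(f_j)|&\le\eta,\\
|\mu({\cal Q}(f_j)\cap{\cal Q}(f_{j'}))-\alpha(f_j)\alpha(f_{j'})|&\le\eta
\end{split}
\end{equation}
whenever $u_j,u_{j'}$ are good and $j\ne j'$.

To see this, work first under $\Pr$, with a single pair $u,u'$. These vectors
are proportional with probability $o(1)$. By \ref{prop:vectors} and
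\ref{lm:fibers}, the expectation of ${\bf 1}_{u\ {\rm good}}\,\kappa(bF_u)$ is
$O(Z^{-1})$. Apply \ref{prop:mixing} to a constant multiple of the map
$f\mapsto\Phi(bf)$, extended by zero when $bf\notin{\cal G}(L)$. It shows
that the expectation of
${\bf 1}_{u,u'\ {\rm good}}\langle\Phi(bF_u),\Phi(bF_{u'})\rangle$ is
$O(Z^{-1/42})+o(1)$. By \ref{prop:vectors} and Markov's inequality, the
probability that $u,u'$ are good and violate (\ref{eq:indep}) is arbitrarily
small when first $Z$ and then $H$ are large. By \ref{prop:transfer} the same
holds under $\Pr^*$ on ${\cal A}$. Summing over the pairs $j,j'$ proves the
claim.

By (\ref{eq:good}), outside a further set of probability $2\eps'$ the number
$m_1$ of good $u_j$ is at least $m/2$. Fix $a,F,u_1,\dots,u_m$ outside both
exceptional sets. For $q=(q_1,\dots,q_R)$ let ${\cal N}(q)$ be the number of
good $u_j$ with $q\in{\cal Q}(f_j)$. By (\ref{eq:indep}),
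$$
\int\Bigl({\cal N}-\sum_{u_j\ {\rm good}}\alpha(f_j)\Bigr)^2d\mu
\le m_1+3\eta m_1^2 .
$$
Hence ${\cal N}(q)\ge m_1\alpha_0/2\ge N$ outside a set of measure at most
$4\alpha_0^{-2}(m_1^{-1}+3\eta)\le2\eps'$.

\

{\em Step 4: points.}
Let $u_j$ be good and $q\in{\cal Q}(f_j)$. Apply \ref{prop:twist} to $f_j$ with
$d_0=ab$. Condition (a) holds because $ab$ and the $q_i$ are squares at the
places of $S$. The primes in condition (b) divide $a\ell$. They are silent for
$F_{u_j}$, and twisting does not change the $2$-torsion, so (b) holds.
The curve $C_{df_j}$ is the fiber of $X_{aq_1\cdots q_R,F}$ over $u_j$. Thus the
surface is rich whenever ${\cal N}(q)\ge N$. The exceptional sets have total
probability at most $5\eps'$, as required.

\

Let $c_v$ be the probability that $X_{a,F}(\Q_v)\ne\emptyset$ when $a$ and the
coefficients of $F$ are chosen uniformly in $\Z_p$ (for $v=p$) or in $[-1,1]$
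(for $v=\infty$).

\begin{thm}\label{thm:hasse}
Let $n\ge4$ be even and $N\ge1$. Let $A=A(H)\le H$ tend to infinity with $H$,
for example $A=H$. Consider the surfaces $X_{a,F}$ with $0<|a|\le A$ and
$F\in{\cal F}(H)$. The proportion of them which are locally soluble, but have
fewer than $N$ fibers with infinitely many rational points, tends to $0$.
In particular, the Hasse principle holds for $100\%$ of them. The proportion
with a rational point tends to $\prod_vc_v$, and this product is positive.
\end{thm}

{\em Proof.}
Let $\eps,S,R,Z$ be as in \ref{prop:main}. Let $\phi(a)$ be the proportion of
$F\in{\cal F}(H)$ for which $X_{a,F}$ is $S$-soluble but not rich. By
\ref{prop:main} and \ref{lm:katai}, the mean of $\phi$ is at most $10\eps$ for
large $H$. This proves the first assertion.

Solubility over $\Q_v$ is locally constant among smooth surfaces. So the
proportion of $S$-soluble surfaces tends to $\prod_{v\in S}c_v$. Letting $S$
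grow and $\eps\ra0$ gives the limit. Each $c_v$ is clearly positive. Let
$p\ge5$. If $p\nmid a$, there is a $\Q_p$-point unless $p$ divides both
$\Delta(F_{(1,0)})$ and $\Delta(F_{(0,1)})$. If $p\mid a$, there is one unless
$\rho_p(F)=0$. As in \ref{lm:regular}, the last event has probability
$O(p^{-1})$. Hence $c_p=1-O(p^{-2})$.

\begin{thm}\label{thm:k3}
Let $n=4$, and order the surfaces as in \ref{thm:hasse}. Then $X_{a,F}(\Q)$ is
Zariski dense for $100\%$ of the locally soluble K3 surfaces $X_{a,F}$.
\end{thm}

{\em Proof.}
We may assume that the curve $F=0$ is smooth. The discriminant of $F$ with
respect to $(s,t)$ is then a non-zero form of degree $24$ in $(x,y)$. Above
each of its zeros the curve has at most $4$ points. So all but at most $96$ of
the smooth fibers over $(s:t)$ satisfy the condition on the root in
\ref{prop:salient}. Apply \ref{thm:hasse} with $N=97$.

\section{Enriques surfaces}

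We recall Horikawa's description (cf.\ \cite{bpv}, Chapter VIII). Let $n=4$,
and let $F$ be invariant under $(x,s)\mapsto(-x,-s)$. Such a form has $13$
coefficients. Suppose that the curve $F=0$ is smooth and avoids the four fixed
points on $\P^1\times\P^1$, as it does for $100\%$ of the invariant forms. Then
$(x,y;s,t;w)\mapsto(-x,y;-s,t;-w)$ is an involution without fixed points on the
K3 surface $X_{1,F}$. The quotient ${\cal E}_F$ is an Enriques surface, and
a general Enriques surface over $\C$ arises in this way.

\begin{thm}\label{thm:enriques}
For every $\eps>0$ there is a number $B$ with the following property. For
large $H$, and for all but a proportion $\eps$ of the invariant forms
$F\in{\cal F}(H)$, there is an integer $0<|d|\le B$ such that the
$\Q(\sqrt d)$-points are Zariski dense in $X_{1,F}$ and in ${\cal E}_F$.
In particular, all of these surfaces have dense rational points over the one
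number field generated by the $\sqrt d$ with $|d|\le B$.
\end{thm}

{\em Proof.}
It suffices to treat $X_{1,F}$. We use only the fiber given by
$f_0=F_{(1,1)}$. Its five coefficients are sums of disjoint sets of two or
three coefficients of $F$. So $\|f_0\|\le3H$, every value of $f_0$ has
probability $O(H^{-5})$, and $f_0$ becomes equidistributed modulo every fixed
integer. At each step below we discard an arbitrarily small proportion of the
forms $F$.

By \ref{lm:count}(1) and equidistribution we may assume that $f_0$ is
irreducible, that $|\Delta(f_0)|\gg H^6$, and that the square factors of
$\Delta(f_0)$ are bounded. Let $S$ contain all primes which can occur in these
factors. In each class of $\prod_{v\in S}\Q_v^*/\Q_v^{*2}$ choose a large finite
number of representatives (\ref{eq:b}), with distinct primes $\ell$. Since
$\sigma_\ell\ge\frac14$, we may assume that in each class one of these primes is
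silent for $f_0$. Take such a representative $b$ in the class of $f_0(1,0)$,
and put $f=bf_0$. Then $C_f$ is locally soluble, and $f\in{\cal S}(3|b|H)$ for
suitable fixed $\delta$ and $M$.

There are finitely many $b$. By \ref{lm:count}(3) we may fix $R$ and assume
that $f\in{\cal G}(3|b|H)$. By \ref{prop:vectors} we may then fix a system of
large size and assume that $\mu({\cal Q}(f))>0$. Choose
$(q_1,\dots,q_R)\in{\cal Q}(f)$ with $q_i\in P_i$, and put $d=bq_1\cdots q_R$.
This number is bounded independently of $F$ and $H$. By \ref{prop:twist} with
$d_0=1$, the curve $C_{df_0}$ has infinitely many rational points. Thus the
fiber $C_{f_0}$ has infinitely many points over $\Q(\sqrt d)$.

It remains to check the condition on the root in \ref{prop:salient}. It holds
if the resultant of $f_0$ and the discriminant of $F$ with respect to $(s,t)$
is not zero. This resultant is a polynomial in the $13$ coefficients. It does
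not vanish for
$$
F=(x^4+y^4)s^4+(x^4-3y^4)t^4,
$$
since here $f_0=2(x^4-y^4)$, and at each root of $f_0$ the form $F$ is a
non-zero multiple of $s^4-t^4$. Hence it is non-zero for $100\%$ of the
invariant forms, and \ref{prop:salient} applies.

\end{document}
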